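\documentclass[review,3p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}

\begin{frontmatter}
\title{Van der Waerden's conjecture for polynomials of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Van der Waerden predicted that when a random integer polynomial of degree $n$ fails to have Galois group $S_n$, the reason is almost always that it is reducible. We prove this for polynomials with bounded coefficients and $n\to\infty$. If the coefficients are drawn independently from a finitely supported law which is not constant modulo any prime, then the probability that the polynomial is irreducible and its Galois group is not $S_n$ is at most $\exp(-n^{\gamma})$ for large $n$, where $\gamma>0$ is absolute. Together with Kogler's irreducibility theorem, this shows that a random $0,1$-polynomial fails to have Galois group $S_n$ with probability $\sqrt{2/(\pi n)}+O(1/n)$. Very little randomness is needed: if only $(\log n)^{O(1)}$ consecutive coefficients are random and the others are fixed almost arbitrarily, then with high probability every non-cyclotomic irreducible factor has full symmetric Galois group. The results are unconditional. The main tool is a geometric sieve for sums of independent random vectors, which controls ramification at all large primes at once.
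\end{abstract}
\end{frontmatter}

\section{Introduction}

The study of random invariable generation grew out of a practical question of Dixon \cite{Dixon}: how quickly can one confirm that an integer polynomial of degree $n$ has Galois group $S_n$ by factorising it modulo primes? Four random permutations invariably generate $S_n$ with probability bounded away from zero \cite{PPR}, three do not \cite{EFG}, and McKemmie \cite{McK} found the same threshold in the finite classical groups over large fields. Dixon's test is worth running because $S_n$ is expected to be the answer almost always. This paper is about that expectation. How often is the Galois group smaller than $S_n$, and for what reason?

For monic polynomials of fixed degree $n\ge3$ with coefficients in $[-H,H]$, van der Waerden \cite{vdW} suggested that, as $H\to\infty$, the reducible polynomials account for almost all of the exceptions. Bhargava \cite{Bha} proved that the number of exceptions has the same order of magnitude as the number of reducible polynomials. See \cite{ACD} for the stronger, asymptotic form of the conjecture.

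We work in the opposite regime, where the coefficients are small and the degree tends to infinity. The model case, introduced by Odlyzko and Poonen \cite{OP}, is the \emph{random $0,1$-polynomial} $x^n+a_{n-1}x^{n-1}+\dots+a_1x+1$, in which the $a_j$ are independent and uniform on $\{0,1\}$. Konyagin \cite{Kon99} showed that it rarely has factors of small degree. Bary-Soroker and Kozma \cite{BK} used the theorem on four permutations to prove that the Galois group contains $A_n$ with high probability when the coefficients are uniform on $\{1,\dots,210\}$. This was extended to many other laws by Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK}, and to all non-degenerate finitely supported laws by Breuillard and Varj\'u \cite{BV} under the Riemann hypothesis for Dedekind zeta functions. Irreducibility in the model case is now known unconditionally.

\begin{theorem}[Kogler {\cite[Theorems 1.1 and 1.2]{Kog}}]\label{kogler}
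Let $f$ be a random $0,1$-polynomial of degree $n$.
\begin{enumerate}[(a)]
\item The probability that $f$ is reducible is $\sqrt{2/(\pi n)}+O(1/n)$.
\item There is a constant $\kappa>0$ such that, with probability $1-O(\exp(-\kappa n/(\log n)^4))$, $f$ is a product of cyclotomic polynomials and one non-cyclotomic irreducible polynomial.
\end{enumerate}
\end{theorem}

None of these results separates $S_n$ from $A_n$, a problem raised in \cite{BV}. Blachar, Breuillard and Kozma \cite{BBK} have recently obtained $S_n$ with probability tending to $1$ for a class of bounded laws. We refer to their introduction for related work, including the fact that for any fixed non-degenerate finitely supported law the discriminant is a non-zero square with probability tending to $0$. Van der Waerden's prediction asks for much more, namely that all proper transitive groups together occur with probability $o(n^{-1/2})$. We know of no earlier bound of this strength, even under the Riemann hypothesis.

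Here is the difficulty, in heuristic terms. The sign of a Frobenius element depends on its long cycles, which are hard to control when the coefficients are restricted. One can look for a transposition in an inertia group instead. But a prime $p$ supplies one with probability about $1/p$, so with probability of order $1/\log n$ all primes up to a given power of $n$ fail to do so. Our approach is to control ramification at all large primes, however large they are.

\begin{definition}
Let $H\ge1$ be an integer and let $0<\rho<1$. An integer-valued random variable $a$ is \emph{$(H,\rho)$-spread} if its values lie in an interval of length $H$, and $\Prob(a\equiv b \bmod p)\le\rho$ for every integer $b$ and every prime $p$.
\end{definition}

For example, a uniform element of $\{0,1\}$ is $(1,1/2)$-spread.

\begin{notation}
We write $\Gal(g)$ for the Galois group of $g$ over $\Q$, acting on the roots of $g$, and $\Phi_e$ for the $e$th cyclotomic polynomial. We write $\|P\|$ for the sum of the absolute values of the coefficients of a polynomial $P$, and $M(P)$ for its Mahler measure. Recall from \cite[Section 1.6]{BG} that $M$ is multiplicative, that $M(P)\ge1$ for non-zero integer polynomials, and that $M(P)\le\|P\|\le2^{e}M(P)$, where $e$ is the sum of the partial degrees of $P$. Throughout, $c=1/2000$.
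\end{notation}

In our main theorem only a short block of coefficients has to be random.

\begin{theorem}\label{main}
Let $n$ be sufficiently large in terms of $H$ and $\rho$, and let $I\subseteq\{1,\dots,n-1\}$ be a set of $\ell\ge(\log n)^{1/c}$ consecutive integers. Let $f=\sum_{j=0}^na_jx^j$, where the $a_j$ with $j\in I$ are independent and $(H,\rho)$-spread and the other $a_j$ are fixed integers. Suppose that, for every outcome,
\begin{enumerate}[(i)]
\item $a_0a_n\ne0$, and $|a_j|\le\exp(\ell^c)$ for all $j$;
\item $\gcd(a_j:j\le\ell^c)=\gcd(a_{n-j}:j\le\ell^c)=1$.
\end{enumerate}
Then, with probability at least $1-\exp(-\ell^c)$, every irreducible factor $g$ of $f$ either is cyclotomic of degree at most $\ell^{1/4}$ or satisfies $\Gal(g)=S_{\deg g}$.
\end{theorem}

Condition (ii) is automatic if $a_0=a_n=1$. When all the coefficients are random, we obtain the large-degree form of van der Waerden's conjecture with a great deal of room to spare.

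\begin{corollary}\label{vdw}
Let $\mu$ be a finitely supported law on $\Z$ which is not supported on one residue class modulo any prime. Let $f=x^n+a_{n-1}x^{n-1}+\dots+a_0$, where the $a_j$ are independent with law $\mu$, conditioned on $a_0\neq0$. For large $n$,
\[
\Prob(f\text{ is irreducible and }\Gal(f)\ne S_n)\le\exp(-n^{c/2}).
\]
In particular $\Prob(\Gal(f)\neq S_n)\sim\Prob(f\text{ is reducible})$ as $n\to\infty$.
\end{corollary}

In the model case, Theorem~\ref{kogler} then gives the exact asymptotic.

\begin{corollary}\label{zeroone}
If $f$ is a random $0,1$-polynomial of degree $n$, then
\[
\Prob(\Gal(f)\ne S_n)=\sqrt{\frac{2}{\pi n}}+O\Big(\frac1n\Big).
\]
With probability $1-O(\exp(-n^{c/2}))$, the non-cyclotomic part of $f$ is irreducible and has full symmetric Galois group.
\end{corollary}

In Section~\ref{inertia} we show that an irreducible polynomial has full symmetric Galois group unless many primes do worse than give it a single double root. Having two double roots, or a triple root, is a condition of codimension two. In a large box such conditions are handled by the geometric sieve of Ekedahl \cite{Eke} and Poonen \cite{Poo}, but that sieve says nothing when each coordinate takes only two values. Section~\ref{sieve}, which contains the main new idea, gives a substitute in which independence takes the place of the length of the box. In Section~\ref{regular} we verify its hypothesis for roots which generate a large finite field and have large multiplicative order. Section~\ref{exceptional} shows that the remaining roots contribute little, and Section~\ref{proof} completes the proofs.

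\section{Inertia groups and multiple roots}\label{inertia}

Let $g\in\Z[x]$ be primitive of degree $k$. We regard its reduction modulo $p$ as a binary form of degree $k$, so that it has $k$ roots in $\overline{\F}_p\cup\{\infty\}$, counted with multiplicity. Let $m_p(g)$ be the sum of the multiplicities of those roots which are not simple. Thus $m_p(g)\le2$ if and only if all roots are simple except possibly for one double root.

The following criterion is a quantitative version of the argument, used by Osada \cite{Osa} for trinomials, which combines inertia transpositions with Minkowski's theorem.

\begin{proposition}\label{minkowski}
Let $g\in\Z[x]$ be primitive and irreducible of degree $k$. If $\Gal(g)\ne S_k$, then
\[
k\log(\pi/2)\le(1+\log_2k)\sum_{p\,:\,m_p(g)\ge3}m_p(g)\log p.
\]
\end{proposition}

\begin{proof}
Put $G=\Gal(g)$. Call two roots equivalent if they are equal or if the transposition exchanging them lies in $G$. This is a $G$-invariant equivalence relation, and it has $r\ge2$ classes because $G\neq S_k$. Let $F$ be the field generated by one root, and let $F_0\subseteq F$ be the fixed field of the stabiliser of its class. Then $[F_0:\Q]=r$.

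An inertia group at $p$ preserves the reduction of each root, so it moves at most $m_p(g)$ roots. Every transposition in $G$ fixes every class. Hence $F_0$ is unramified at $p$ if $m_p(g)\le2$.

Let $e_i$ and $f_i$ be the ramification indices and residue degrees of $F$ above $p$. The number of roots moved by inertia is $\sum_{e_i>1}e_if_i$. The standard bound for the different \cite[Theorem III.2.6]{Neu} gives
\[
v_p(\Delta_F)\le\sum_if_i\big(e_i-1+e_iv_p(e_i)\big)\le(1+\log_2k)\,m_p(g),
\]
where $\Delta_F$ is the discriminant of $F$. Now $\Delta_{F_0}^{k/r}$ divides $\Delta_F$, and is divisible only by primes with $m_p(g)\ge3$. The result follows from Minkowski's bound $|\Delta_{F_0}|\ge(\pi/4)^r(r^r/r!)^2\ge(\pi/2)^r$.
\end{proof}

From now on, $f$, $I$ and $\ell$ are as in Theorem~\ref{main}, and $t=\lfloor\ell^{1/500}\rfloor$. We may assume that $t$ is large in terms of $H$ and $\rho$, and we have
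\begin{equation}\label{sizes}
\ell\ge t^{500},\qquad \log n\le\ell^c\le2t^{1/4},\qquad |a_j|\le\exp(2t^{1/4}).
\end{equation}

\begin{definition}
A \emph{point} above $p$ is an element $\alpha\in\overline{\F}_p\cup\{\infty\}$. Put $q(\alpha)=|\F_p(\alpha)|$, with $q(\infty)=p$. The point $\alpha$ is \emph{regular} if $\alpha\notin\{0,\infty\}$, its multiplicative order exceeds $t^{25}$, and $q(\alpha)>\exp(t^{10})$. Otherwise it is \emph{exceptional}.
\end{definition}

We will use Dobrowolski's theorem \cite{Dob} in the following form. There is an absolute constant $\kappa>0$ such that every irreducible $g\in\Z[x]$ of degree $k\ge1$, other than $\pm x$ and the polynomials $\pm\Phi_e$, satisfies
\begin{equation}\label{dobrowolski}
\log M(g)\ge\kappa/(\log 3k)^3.
\end{equation}
Call a polynomial \emph{ternary} if it is non-zero and its coefficients lie in $\{-1,0,1\}$. The next lemma, and the way we use it, are adapted from Konyagin \cite{Kon92} and Breuillard and Varj\'u \cite{BV}.

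\begin{lemma}\label{cyclotomic}
Let $N$ be sufficiently large and let $P,Q$ be ternary polynomials of degree less than $N$. If a monic irreducible polynomial $h\ne x$ divides both $P(x)$ and $Q(x^{N^2})$, then $h=\Phi_e$ for some $e\le2N^2$.
\end{lemma}

\begin{proof}
We have $h\in\Z[x]$ and $\deg h<N$. The complex roots of $Q$ have modulus less than $2$, so those of $h$ have modulus less than $2^{1/N^2}$. Thus $M(h)\le2^{1/N}$, and $h=\Phi_e$ for some $e$ by \eqref{dobrowolski}. Finally, $\sqrt{e/2}\le\varphi(e)<N$.
\end{proof}

\section{A geometric sieve for sums of independent vectors}\label{sieve}

In this section $R=\Z[x,y]$, and all implied constants are absolute. The \emph{size} of a non-zero $Q\in R$ is $\sigma(Q)=\max(\deg Q,\log\|Q\|)$, and $\sigma(0)=0$. We have $\sigma(PQ)\le\sigma(P)+\sigma(Q)$, and a sum of $\nu$ elements of size at most $K$ has size at most $K+\log\nu$. By the inequalities for the Mahler measure, every divisor of a non-zero $Q$ has size at most $3\sigma(Q)$.

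\begin{definition}
Let $K\ge2$. The following prime ideals of $R$ are called \emph{cells of complexity at most $K$}.
\begin{itemize}
\item In dimension $3$: the zero ideal.
\item In dimension $2$: the ideals $(P)$, where $P$ is a prime element of $R$ (possibly a rational prime) with $\sigma(P)\le K$.
\item In dimension $1$: the ideals $(p,P)$, where $p$ is a prime with $\log p\le K$ and $P\bmod p$ is irreducible of degree at most $K$; and the kernels of evaluation at pairs $(\xi_1,\xi_2)$ of algebraic numbers whose minimal polynomials over $\Z$ have size at most $K$.
\item In dimension $0$: all maximal ideals.
\end{itemize}
\end{definition}

\begin{definition}
A random vector $V\in R^m$ is \emph{$E$-generic} at a maximal ideal $\fm$ if
\[
\Prob\big(\Psi(V\bmod\fm)=0\big)\le1/E
\]
for every non-zero $\Psi\in(R/\fm)[z_1,\dots,z_m]$ of degree at most $E$.
\end{definition}

Genericity concerns one maximal ideal at a time. The sieve turns it into a statement about infinitely many at once, provided that the number of equations exceeds the dimension.

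\begin{theorem}\label{geometric}
There is an absolute constant $A$ with the following property. Let $0\le d<m\le4$, $K\ge2$, $0<\eta\le1$ and $E\ge(K/\eta)^A$. Let $\fp$ be a cell of dimension $d$ and complexity at most $K$. Let $b\in R^m$, let $V_0,\dots,V_d$ be independent random vectors in $R^m$, and suppose that all their coordinates always have size at most $K$. If $\mathcal G$ is a set of maximal ideals containing $\fp$ at which every $V_i$ is $E$-generic, then
\[
\Prob\big(b+V_0+\dots+V_d\equiv0\bmod\fm\text{ for some }\fm\in\mathcal G\big)\le\eta.
\]
\end{theorem}

The proof interpolates a polynomial through a random sample, in the spirit of the degree reduction of Guth and Katz \cite{GK}. It requires two lemmas about cells. Let $W_\fp(T)$ be the number of classes modulo $\fp$ which contain an element of size at most $T$.

\begin{lemma}\label{growth}
If $\fp$ is a cell of dimension $d\ge1$ and complexity at most $K$, then $\log W_\fp(T)=O(K^3T^d)$ for $T\ge1$.
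\end{lemma}

\begin{proof}
We may take $T$ to be an integer. For $\fp=0$ and $\fp=(p)$, count coefficients. For $\fp=(p,P)$, the polynomials of degree at most $T$ span a subspace of $R/\fp$ of dimension at most $K(T+1)$ over $\F_p$.

Suppose that $\fp=(P)$ with $P$ non-constant, say $\deg_yP\ge1$. Let $L\in\Z[x]$ be the leading coefficient of $P$ in $y$. If $\sigma(Q)\le T$, then $T$ steps of pseudo-division give $L^TQ\equiv Q_1\bmod P$ with $\deg_yQ_1<K$ and $\sigma(Q_1)=O(KT)$, since each step increases the size by at most $K+1$. As $L\notin\fp$, the class of $Q$ is determined by $Q_1$, for which there are $\exp(O(K^3T^2))$ possibilities.

In the remaining case, pseudo-divide by the two minimal polynomials in turn. The remainder has $O(K^2)$ coefficients, each of absolute value $\exp(O(KT))$, and it determines $Q(\xi_1,\xi_2)$.
\end{proof}

\begin{lemma}\label{cut}
Let $\fp$ be a cell of dimension $d\ge1$ and complexity at most $K$, and let $Q\in R\setminus\fp$ have size at most $K$. There is a family of at most $K^{O(1)}$ cells, of dimension $d-1$ and complexity at most $K^{O(1)}$, such that every maximal ideal containing $\fp$ and $Q$ contains a member of the family.
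\end{lemma}

\begin{proof}
If $\fp=0$, use the prime factors of $Q$. If $\fp=(p)$, use the irreducible factors of $Q\bmod p$. If $\fp=(p,P)$, there are at most $K^2$ maximal ideals in question, by B\'ezout's theorem.

Suppose that $\fp=(P)$ with $P$ non-constant. The ideal $(P,Q)$ contains a non-zero $B_1\in\Z[x]$ of size $O(K^2)$: take $P$ or $Q$ if one of them does not involve $y$, and their resultant in $y$ otherwise. Likewise it contains a non-zero $B_2\in\Z[y]$ of size $O(K^2)$. A maximal ideal $\fm\supseteq(P,Q)$ contains prime factors $P_1$ of $B_1$ and $P_2$ of $B_2$. If one of these is a rational prime $p$, then $\fm$ contains the cell given by $p$ and an irreducible factor of the non-zero polynomial $P\bmod p$. Otherwise $R/(P_1,P_2)=\Z[x]/(P_1)\otimes\Z[y]/(P_2)$ is torsion-free. Its minimal primes therefore have characteristic zero, so they are kernels of evaluation at pairs of roots of $P_1$ and $P_2$, and $\fm$ contains one of them.

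Finally, let $\fp$ be the kernel of evaluation at $(\xi_1,\xi_2)$, and let $L$ be the product of the leading coefficients of the two minimal polynomials. Then $L^{\deg Q}Q(\xi_1,\xi_2)$ is a non-zero algebraic integer of degree at most $K^2$, whose conjugates have modulus at most $\exp(O(K^2))$. The constant term of its minimal polynomial is a non-zero integer in $\fp+(Q)$ with $O(K^4)$ prime factors. Above each rational prime, at most $K^2$ maximal ideals contain the minimal polynomials of both $\xi_1$ and $\xi_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geometric}]
We use induction on $d$, allowing $A$ to increase at each step. For $d=0$, apply genericity to the polynomial $b_1+z_1$.

Let $d\ge1$, and put $u=V_0+\dots+V_{d-1}$ and $v=b+V_d$. Their coordinates have size at most $2K$. Say that $u$ and $v$ \emph{meet at} $\fm$ if $\fm\in\mathcal G$ and $u+v\equiv0\bmod\fm$. Suppose, for a contradiction, that they meet somewhere with probability greater than $\eta$. Call a value of $v$ \emph{rich} if $u$ meets it with probability at least $\eta/2$. Then $v$ is rich with probability greater than $\eta/2$.

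\emph{Step 1: parameters.} Let $D=\lceil C(K^7/\eta)^2\rceil$, where $C$ is a large absolute constant, and write $W=W_\fp$. Note that $W(1)\ge2$. Put $T_j=2^{j+2}KD$. If $\log W(T_{i+1})>2^{21}\log W(T_i)$ for all $i<j$, then Lemma~\ref{growth} gives $2^{21j}=O(2^{3j}K^6D^3)$, that is, $2^j=O(K^{1/3}D^{1/6})$. So there is a number $T$ such that
\begin{equation}\label{doubling}
4KD\le T=O(K^{4/3}D^{7/6}),\qquad \log W(2T)\le2^{21}\log W(T).
\end{equation}
Let $\nu=\binom{D+m}{m}$ and $N=\lfloor\nu/2^{22}\rfloor$. Since $m>d$, we have $\nu\ge D^{d+1}/24$. Since $d\le3$, Lemma~\ref{growth} gives $\log W(3T)=O(K^7D^{d+1/2})$. Hence, if $C$ is large enough,
\begin{equation}\label{union}
W(3T)\exp(-\eta N/4)\le1/2.
\end{equation}

\emph{Step 2: the meeting points do not lie on a small hypersurface.} Fix a rich $v$, and let $Q\notin\fp$ have size at most $3T$. Lemma~\ref{cut} supplies at most $K'$ cells of dimension $d-1$ and complexity at most $K'$, where $3T\le K'\le T^{O(1)}$. Apply the induction hypothesis to each of them, with $v$ in place of $b$ and $\eta/(4K')$ in place of $\eta$. This is allowed for large $A$, because $K'\le(K/\eta)^{O(1)}$. We find that $u$ meets $v$ at an ideal containing $Q$ with probability at most $\eta/4$. So $u$ meets $v$ at an ideal not containing $Q$ with probability at least $\eta/4$.

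Let $u_1,\dots,u_N$ be independent copies of $u$. Call $v$ \emph{covered} if, for every $Q\notin\fp$ of size at most $3T$, some $u_i$ meets $v$ at an ideal not containing $Q$. Only the class of $Q$ modulo $\fp$ matters here, so by \eqref{union} each rich $v$ is covered with probability at least $1/2$. We can therefore fix $u_1,\dots,u_N$ so that the random vector $v$ is covered with probability greater than $\eta/4$.

\emph{Step 3: interpolation.} Choose representatives of size at most $T$ for the $W(T)$ classes, and consider the $W(T)^\nu$ polynomials in $R[z_1,\dots,z_m]$ of degree at most $D$ with these coefficients. At a vector whose coordinates have size at most $2K$, each takes a value of size at most $T+2KD+\log\nu\le2T$. By \eqref{doubling} we have $W(2T)^N<W(T)^\nu$, so two of these polynomials agree modulo $\fp$ at all of $-u_1,\dots,-u_N$. Let $\Psi$ be their difference. Then $\Psi\not\equiv0\bmod\fp$ and $\Psi(-u_i)\in\fp$ for all $i$. The coefficients of $\Psi$ and all the values $\Psi(v)$ have size at most $3T$.

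If $u_i$ meets $v$ at $\fm$, then $\Psi(v)\equiv\Psi(-u_i)\equiv0\bmod\fm$. Taking $Q=\Psi(v)$ in the definition, we see that $\Psi(v)\in\fp$ whenever $v$ is covered. Next take $Q$ to be a coefficient of $\Psi$ outside $\fp$. Since some $v$ is covered, there is an $\fm\in\mathcal G$ with $Q\notin\fm$. Modulo this $\fm$, the polynomial $\Psi(b+z)$ is non-zero, has degree at most $D$, and vanishes at $V_d$ with probability greater than $\eta/4$. For large $A$ we have $E\ge\max(D,4/\eta)$, so this contradicts genericity.
\end{proof}

\section{Regular points}\label{regular}

In this section we apply the sieve to prove the following.

\begin{proposition}\label{regularprop}
With probability $1-O(\exp(-t^{1/3}))$, the following holds for all primes $p$ simultaneously: at most one regular point is a multiple root of $f\bmod p$, and no regular point is a root of multiplicity three or more.
\end{proposition}

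To verify genericity we treat linear conditions first, and then pass to polynomial conditions.

\begin{lemma}\label{linear}
Let $(w_j)_{j\ge0}$ be a linear recurrence sequence in $\overline{\F}_p$ whose minimal polynomial has degree at most $t$ and has a regular root $\alpha$. If $J\subseteq I$ consists of at least $t^{10}$ consecutive integers, then $\sum_{j\in J}a_jw_j$ takes each value with probability at most $\rho^t$.
\end{lemma}

\begin{proof}
Call $S\subseteq J$ \emph{free} if every relation $\sum_{i\in S}b_iw_i=0$ with integers $|b_i|\le H$ has all $b_i$ divisible by $p$. Suppose that there is a free set $S$ of size $t$. Given the other coefficients, the value of the sum determines $a_i\bmod p$ for all $i\in S$, and the lemma follows.

Otherwise, let $S$ be a maximal free set, so that $|S|<t$. For every $j\in J$ there is a relation $bw_j=\sum_{i\in S}b_iw_i$ with $1\le b\le H$, $p\nmid b$ and $|b_i|\le H$. Put $N=t^3$. Grouping terms according to $b$, we see that the sums of at most $N$ terms $w_j$ with $j\in J$ take at most $(2HN+1)^{Ht}$ values.

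Let $j_0=\min J$ and $L\in\{1,N^2\}$. As $\varepsilon$ runs over $\{0,1\}^N$, the vector
\[
\Big(\sum_{i=0}^{N-1}\varepsilon_iw_{j_0+Li+s}\Big)_{0\le s<t}
\]
takes at most $(2HN+1)^{Ht^2}<2^N$ values. Hence there is a ternary polynomial $P_L=\sum_{i<N}e_ix^i$ such that $\sum_ie_iw_{j+Li}=0$ for $j_0\le j<j_0+t$. By the recurrence, this holds for all $j\ge j_0$. So the minimal polynomial of $(w_j)$ divides $x^{j_0}P_L(x^L)$, and $P_L(\alpha^L)=0$.

Let $h\in\Z[x]$ be a monic irreducible factor of $P_1$ with $h(\alpha)=0$, and put $Q(x)=P_{N^2}(x^{N^2})$. The order of $\alpha$ exceeds $2N^2$, so $h\nmid Q$ by Lemma~\ref{cyclotomic}. Therefore $\Z[x]/(h,Q)$ is a finite ring. Since $M(h)\le N$, its order is
\[
\prod_{\xi\in\mathbb{C},\ h(\xi)=0}|Q(\xi)|\le N^NM(h)^{N^3}\le N^{N+N^3}<\exp(t^{10}).
\]
This ring maps onto $\F_p(\alpha)$, which contradicts the regularity of $\alpha$.
\end{proof}

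A polynomial $\lambda$ over $\overline{\F}_p$ is \emph{additive} if $\lambda(z+z')=\lambda(z)+\lambda(z')$ identically. Equivalently, it is a linear combination of the monomials $z_i^{p^s}$. The next lemma is a probabilistic version of the zero estimates on group varieties of Masser and W\"ustholz \cite{MW}. We use two facts about affine varieties, for which see \cite{Hei}. If $Z$ and $Z'$ are irreducible, then the degrees of the components of $Z\cap Z'$ have sum at most $\deg Z\deg Z'$. A proper irreducible subvariety of degree $D$ of affine space lies in a hypersurface of degree at most $D$.

\begin{lemma}\label{zero}
Let $m\le4$, $E\ge1$ and $0<\delta\le1$. Let $U_1,\dots,U_4$ be independent random vectors in $\overline{\F}_p^{\,m}$. Suppose that, for every $i$ and every non-zero additive polynomial $\lambda$ of degree at most $E^4$, the variable $\lambda(U_i)$ takes each value with probability at most $\delta$. Then every non-zero polynomial $\Psi$ of degree at most $E$ satisfies
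\[
\Prob\big(\Psi(U_1+\dots+U_4)=0\big)\le2E^4\delta^{1/8}.
\]
\end{lemma}

\begin{proof}
First let $\Gamma$ be an additive subgroup of $\overline{\F}_p^{\,m}$ contained in a hypersurface, and let $\lambda$ be a non-zero polynomial of least degree vanishing on $\Gamma$. Then $\lambda$ is additive. Indeed, for $\gamma\in\Gamma$ the polynomial $\lambda(z+\gamma)-\lambda(z)$ has smaller degree and vanishes on $\Gamma$, so it is zero. For fixed $z$, the polynomial $z'\mapsto\lambda(z+z')-\lambda(z)-\lambda(z')$ therefore vanishes on $\Gamma$. It also has smaller degree, so it too is zero.

We claim that if $0\le e<m$, $D^{2^e}\le E^8$, and $Z$ is irreducible of dimension at most $e$ and degree at most $D$, then
\begin{equation}\label{variety}
\Prob(U_1+\dots+U_{e+1}\in Z)\le2D^e\delta^{1/2^e}.
\end{equation}
For $e=0$ the variety is a point, and this is clear. Let $e\ge1$, so that $D\le E^4$. Write $S=U_1+\dots+U_e$, and let $U,U'$ be independent copies of $U_{e+1}$, independent of $S$. The group $\Gamma=\{\gamma:Z+\gamma=Z\}$ lies in a translate of $Z$, and hence in the kernel of a non-zero additive polynomial of degree at most $D$. Thus $\Prob(U-U'\in\Gamma)\le\delta$. If $U-U'\notin\Gamma$, then $(Z-U)\cap(Z-U')$ has at most $D^2$ components, each of dimension at most $e-1$ and degree at most $D^2$. By the Cauchy--Schwarz inequality and induction,
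\[
\Prob(S+U\in Z)^2\le\Prob(S+U\in Z,\ S+U'\in Z)\le\delta+2D^{2e}\delta^{1/2^{e-1}},
\]
which gives \eqref{variety}.

The hypersurface $\Psi=0$ has at most $E$ components, each of degree at most $E$. Condition on the $U_i$ with $i>m$, and apply \eqref{variety} with $e=m-1$ to the corresponding translates of these components.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{regularprop}]
Choose sixteen disjoint intervals in $I$, each with $t^{10}$ elements, and arrange them in four blocks $B_0,\dots,B_3$ of four intervals each. We will apply Theorem~\ref{geometric} to sums $\sum_{j=0}^na_j\mathbf{w}_j$, for three choices of vectors $\mathbf{w}_j\in R^m$. For a cell of dimension $d$ we put $V_i=\sum_{j\in B_i}a_j\mathbf{w}_j$ for $0\le i\le d$, condition on all other coefficients, and let $b$ be the sum of the remaining terms. By \eqref{sizes} we can take $K=n$ in each case.

Let $1\le E\le\exp(t^{3/4})$, so that $2E^4\rho^{t/8}\le1/E$. By Lemmas~\ref{linear} and~\ref{zero}, every $V_i$ is $E$-generic at $\fm$ provided that the following holds.
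\begin{itemize}
\item[$(*)$] For every non-zero additive $\lambda$ of degree at most $E^4$, the sequence $\lambda(\mathbf{w}_j\bmod\fm)$ is non-zero and satisfies a linear recurrence of order at most $t$ all of whose characteristic roots are regular.
\end{itemize}
Theorem~\ref{geometric} then shows that the sum vanishes at some such $\fm$ containing the cell with probability at most $nE^{-1/A}$. To check $(*)$, recall that the sequences $\beta^j$ and $j\beta^j$, with $\beta$ running over $\overline{\F}_p^{\,\times}$, are linearly independent. For odd $p$ we may add the sequences $j^2\beta^j$ to this list. Put $Y=\exp(4\sqrt t)$.

\emph{Two multiple roots above a prime $p>Y$.} Take $\mathbf{w}_j=(x^j,jx^j,y^j,jy^j)$, the cell $0$ of dimension $3$, and $E=\exp(\sqrt t)$. Let $\fm$ be the kernel of evaluation at a pair $(\alpha,\beta)$ of distinct regular points above any $p>Y$. Since $E^4<p$, each $\lambda$ in $(*)$ is linear. It gives a sequence $(c_1+c_2j)\alpha^j+(c_3+c_4j)\beta^j$ with the $c_i$ not all zero, so $(*)$ holds. The sum vanishes at $\fm$ if $\alpha$ and $\beta$ are both multiple roots of $f$.

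\emph{A root of multiplicity at least three above a prime $p>Y$.} Take $\mathbf{w}_j=(x^j,jx^j,j^2x^j)$, the cell $(y)$ of dimension $2$, and the same $E$. Let $\fm$ be the kernel of evaluation at $(\alpha,0)$, with $\alpha$ regular above any $p>Y$. The sequences in $(*)$ are $(c_1+c_2j+c_3j^2)\alpha^j$, so $(*)$ holds again. The sum vanishes at $\fm$ if $\alpha$ has multiplicity at least three.

\emph{A multiple root above a prime $p\le Y$.} Fix $p$. Take $\mathbf{w}_j=(x^j,jx^j)$, the cell $(p,y)$ of dimension $1$, and $E=\exp(t^{3/4})$. At $(\alpha,0)$, with $\alpha$ regular, the sequences in $(*)$ are
\[
\sum_{s\,:\,p^s\le E^4}(c_s+c_s'j)\big(\alpha^{p^s}\big)^j.
\]
There are $O(t^{3/4})$ terms. The points $\alpha^{p^s}$ are regular, and they are distinct because $E^4<q(\alpha)$. Hence $(*)$ holds. The sum vanishes at $(\alpha,0)$ if $\alpha$ is a multiple root.

We sum the last bound over $p\le Y$. The total probability of the three events is at most
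\[
2n\exp(-\sqrt t/A)+Yn\exp(-t^{3/4}/A),
\]
which is $O(\exp(-t^{1/3}))$ by \eqref{sizes}.
\end{proof}

\section{Exceptional points}\label{exceptional}

Multiple roots at exceptional points are not rare, but their total contribution to the sum in Proposition~\ref{minkowski} is small.

\begin{proposition}\label{exceptionalprop}
With probability $1-O(\exp(-\sqrt t))$, the following holds for every irreducible factor $g\in\Z[x]$ of $f$ of degree greater than $t^{25}$. If $\mathcal E_p$ is the set of exceptional multiple roots of $g\bmod p$, then
\[
\sum_p|\mathcal E_p|\log p\le t^{52},
\]
and every point of every $\mathcal E_p$ has multiplicity at most $t^{53}$.
\end{proposition}

We need an equidistribution estimate, which we prove by Konyagin's method \cite{Kon92,BV}.

\begin{lemma}\label{equidistribution}
Put $N=t^{12}$. Let $\fa$ be an ideal of $\Z[x]$ of index less than $2^N$, such that $x$ and all $\Phi_e$ with $e\le t^{25}$ are units modulo $\fa$. Then $\Prob(f\in\fa)\le2/[\Z[x]:\fa]$.
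\end{lemma}

\begin{proof}
Let $\psi:\Z[x]/\fa\to\mathbb{R}/\Z$ be a non-zero additive homomorphism, and let $\theta_j\in(-1/2,1/2]$ represent $\psi(x^j)$. We claim that every interval $J=[j_0,j_0+2N^3)$ of non-negative integers contains a $j$ with $|\theta_j|\ge1/N$.

Suppose not. By the pigeonhole principle there are ternary polynomials $P,Q$ of degree less than $N$ such that $\fa$ contains $P(x)$ and $\widetilde Q(x)=Q(x^{N^2})$. Let $\Lambda:\Q[x]\to\mathbb{R}$ be the $\Q$-linear map with $\Lambda(x^j)=\theta_j$. At any shift $x^jP$ or $x^j\widetilde Q$ whose exponents lie in $J$, the value of $\Lambda$ is an integer of absolute value less than $1$, and so is zero. Let $h\in\Z[x]$ be the monic greatest common divisor of $P$ and $\widetilde Q$. We can write $h=B_1P+B_2\widetilde Q$ with $B_i\in\Q[x]$ and both terms of degree less than $N^3$. It follows that $\psi(x^{j_0+i}h)=0$ for $0\le i<N$. By Lemma~\ref{cyclotomic}, $x^{j_0}h$ is a unit modulo $\fa$. Also $1,x,\dots,x^{N-1}$ generate $\Z[x]/\fa$ additively, since $P\in\fa$. Therefore $\psi=0$. This contradiction proves the claim.

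Now let $a$ be $(H,\rho)$-spread. The values which it takes with probability at least $(1-\rho)/(2H+2)$ have total mass greater than $\rho$, so their differences have greatest common divisor $1$. Thus, for $|\theta|\le1/2$, one of these differences $b$ is such that the distance from $b\theta$ to $\Z$ is at least a constant multiple of $|\theta|$, the constant depending only on $H$. If $a'$ is an independent copy of $a$, we obtain
\[
|\mathbb{E}\,e^{2\pi ia\theta}|^2=1-2\,\mathbb{E}\sin^2(\pi(a-a')\theta)\le\exp(-2\kappa'\theta^2)
\]
for some $\kappa'=\kappa'(H,\rho)>0$. By the claim and \eqref{sizes},
\[
|\mathbb{E}\,e^{2\pi i\psi(f)}|\le\exp\big(-\kappa'N^{-2}\lfloor\ell/(2N^3)\rfloor\big)\le2^{-N}.
\]
The lemma follows by Fourier inversion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exceptionalprop}]
We first show that each of the following statements fails with probability $O(\exp(-\sqrt t))$.
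\begin{enumerate}[(a)]
\item No $\Phi_e^t$ with $e\le t^{25}$ divides $f$.
\item No point $\alpha$ with $q(\alpha)\le\exp(t^{52})$ is a root of $f$ of multiplicity greater than $t^{53}$.
\item Over all primes together, and up to conjugacy over the prime field, $f$ has fewer than $t$ multiple roots $\alpha\notin\{0,\infty\}$ with order greater than $t^{25}$ and $q(\alpha)\le\exp(t^{10})$.
\end{enumerate}

Over any field, a non-zero polynomial supported on $s$ consecutive exponents has no non-zero root of multiplicity $s$ or more. Condition on all but $s\le\ell$ consecutive random coefficients. It follows that a given non-zero element of $\mathbb{C}$ or of $\overline{\F}_p$ is a root of $f$ of multiplicity at least $s$ with probability at most $\rho^s$. So (a) fails with probability at most $t^{25}\rho^t$. In (b), the points $0$ and $\infty$ are covered by condition (ii) of Theorem~\ref{main}. There are at most $\exp(2t^{52})$ other points, so (b) fails with probability at most $\exp(2t^{52})\rho^{t^{53}}$.

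For (c), take $t$ pairwise non-conjugate points $\alpha_i$ of the stated kind, above primes $p_i$, with minimal polynomials $D_i$. They are all multiple roots of $f$ if and only if $f\in\fa=\bigcap_i(p_i,D_i^2)$. The index of $\fa$ is $\prod_iq(\alpha_i)^2\le\exp(2t^{11})$, and Lemma~\ref{equidistribution} applies. At most $q$ finite points have $q(\alpha)=q$, so Mertens' theorem gives $\sum_\alpha q(\alpha)^{-2}=O(\log t)$, where the sum is over the points in question. Hence (c) fails with probability at most $2(O(\log t))^t/t!\le e^{-t}$.

Now assume (a), (b) and (c), and let $g$ be as in the statement. In the sum $\sum_p|\mathcal E_p|\log p$, the conjugates of a point $\alpha$ together contribute $\log q(\alpha)$. The points $0$ and $\infty$ contribute at most $\log|a_0a_n|\le t$, and the points in (c) contribute at most $t^{11}$.

It remains to consider roots $\alpha$ of $g\bmod p$ of order $e\le t^{25}$. Write $f=\Phi_e^sf_1$ with $\Phi_e\nmid f_1$. Then $s<t$ by (a), and $g\mid f_1$ because $\deg g>t^{25}$. So $f\bmod p$ vanishes at $\alpha$ to order at least $s+1$, and the integer polynomial $f^{(s)}/s!$ vanishes at $\alpha$. This polynomial is not divisible by $\Phi_e$. Hence $\alpha$ corresponds to a maximal ideal of the finite ring $\Z[x]/(\Phi_e,f^{(s)}/s!)$. By \eqref{sizes}, the order of this ring is at most
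\[
\|f^{(s)}/s!\|^{e}\le\big((n+1)^t\max_j|a_j|\big)^e\le\exp(O(et^{5/4})).
\]
The product of the orders of its residue fields is no larger. Summing over $e$, we see that these points contribute $O(t^{50+5/4})$.

The total is at most $t^{52}$. In particular every $\alpha\in\mathcal E_p$ has $q(\alpha)\le\exp(t^{52})$, so (b) bounds its multiplicity.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

By condition (ii), $f$ is primitive, and so are its factors in $\Z[x]$. Assume the conclusions of Propositions~\ref{regularprop} and~\ref{exceptionalprop}, and let $g$ be an irreducible factor of degree $k>t^{106}$. Regular points contribute at most $2$ to $m_p(g)$. So if $m_p(g)\ge3$, then $\mathcal E_p\neq\emptyset$ and $m_p(g)\le(t^{53}+2)|\mathcal E_p|$. By \eqref{sizes},
\[
(1+\log_2k)\sum_{p\,:\,m_p(g)\ge3}m_p(g)\log p\le(1+\log_2n)(t^{53}+2)t^{52}<k\log(\pi/2).
\]
Proposition~\ref{minkowski} now gives $\Gal(g)=S_k$.

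Next we exclude non-cyclotomic irreducible factors $g$ of degree $k\le t^{106}$. Such a factor is not $\pm x$, and it satisfies $\|g\|\le2^k\|f\|\le2^ke^t$. So there are $\exp(O(t^{212}))$ candidates. Fix one, and let $\xi$ be a complex root of it. By \eqref{dobrowolski}, the absolute logarithmic Weil height of $\xi$ is $k^{-1}\log M(g)\ge t^{-107}$. With $L=t^{108}$, the height of $\xi^L$ is therefore at least $t$. On the other hand, a root of a non-zero integer polynomial with coefficients in $[-H,H]$ has height at most $\log(2H)$. So $\xi^L$ is not such a root. Condition on all coefficients except those with index in $I\cap L\Z$. At most one choice of the remaining coefficients gives $f(\xi)=0$, and hence
\[
\Prob(g\mid f)\le\rho^{\lfloor\ell/L\rfloor}\le\rho^{t^{392}}.
\]
The probability that any candidate divides $f$ is thus at most $e^{-t}$.

We have $t^{106}\le\ell^{1/4}$. The total probability of failure is $O(\exp(-t^{1/3}))$, which is at most $\exp(-\ell^c)$ by \eqref{sizes}. This proves Theorem~\ref{main}. \qed

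\begin{proof}[Proof of Corollary~\ref{vdw}]
The law $\mu$ is $(H,\rho)$-spread for some $H$ and $\rho$. Let $I$ consist of the $\ell=\lfloor n/2\rfloor$ integers starting at $\lceil n/4\rceil$. Since $a_n=1$ and $a_0$ has boundedly many prime factors, condition (ii) fails with probability $O(\rho^{\ell^c})$. It depends only on the coefficients outside $I$. Condition on these and apply Theorem~\ref{main}. An irreducible $f$ has degree greater than $\ell^{1/4}$, so the probability in question is at most $\exp(-\ell^c)+O(\rho^{\ell^c})\le\exp(-n^{c/2})$.

For the last assertion, note that $f(-1)$ is a bounded term plus an independent sum of $\lfloor(n-1)/2\rfloor$ independent copies of $a_2-a_1$. This difference has mean zero, and its support contains $0$ and generates $\Z$. By the local limit theorem, $\Prob(f(-1)=0)$ is at least a positive constant times $n^{-1/2}$. The same lower bound therefore holds for the probability that $f$ is reducible.
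\end{proof}

\begin{proof}[Proof of Corollary~\ref{zeroone}]
Apply Theorem~\ref{main} with $I=\{1,\dots,n-1\}$, and combine it with the two parts of Theorem~\ref{kogler}.
\end{proof}

\begin{remark}
We have not tried to optimise $c$. Our method does not prove irreducibility, for which Corollary~\ref{zeroone} relies on \cite{Kog}. Nor does Theorem~\ref{main} cover laws which are constant modulo a prime, such as random signs. For these, one prime can contribute a multiple of $n$ to the sum in Proposition~\ref{minkowski}. For instance, every polynomial of degree $n=2^s-1$ with coefficients $\pm1$ is congruent to $(x+1)^n$ modulo $2$.
\end{remark}

\end{document}
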